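# The number of N-vertex graphs determined by their spectrum is exp(Θ(N²))

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph on $m$ vertices is an induced subgraph of a connected regular graph on $O(m)$ vertices that is determined by its adjacency spectrum. Hence at least $e^{cN^2}$ graphs on $N$ vertices are determined by their spectrum. The best previous bound, due to Koval and Kwan, was $e^{cN}$. The new bound is optimal up to the constant $c$, and it also holds for the Laplacian and signless Laplacian spectra. The arithmetic input is a version over $\mathbb Z[x]$ of the sieve for gcds of minors that Wang and Stanley used to study Smith normal forms.

## 1. Introduction

A graph is *determined by its spectrum* (DS) if every graph with the same adjacency eigenvalues is isomorphic to it. The conjecture of van Dam and Haemers [2, 5] says that almost all graphs are DS. It would give $2^{(1/2-o(1))N^2}$ DS graphs on $N$ vertices.

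### Previous results

Van Dam and Haemers [2] found $e^{c\sqrt N}$ DS graphs. Koval and Kwan [10] improved this to $e^{cN}$, which is still the bound quoted in the 2026 papers [11, 17]. The known bounds are also exponential for the Laplacian (Hammer and Kelmans [7]) and for the signless Laplacian [10].

Koval and Kwan [10, §1.1] explain why going beyond an exponential bound, even to $\exp(N^{1+\varepsilon})$, appears to need new ideas. They also pose this as an open problem for both Laplacians.

Xiang [17] recently proved that almost all graphs are determined by their spectrum *together with that of the complement*. The second spectrum makes the conjugating orthogonal matrix rational for almost all graphs. That theorem does not exclude ordinary cospectral mates, and we do not use it.

### New results

**Theorem 1.1.** There is an absolute constant $C$ with the following property. For every graph $X$ on $m\ge1$ vertices and every integer $N\ge Cm$, there is a connected regular DS graph on exactly $N$ vertices that contains $X$ as an induced subgraph.

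**Corollary 1.2.** There is $c>0$ such that, for all large $N$, at least $e^{cN^2}$ pairwise non-isomorphic graphs on $N$ vertices are DS. Each of these graphs is also determined by its Laplacian spectrum alone, and by its signless Laplacian spectrum alone.

There are at most $2^{N^2/2}$ graphs on $N$ vertices, so the exponent has the right order for all three matrices. Our constant $c$ is very small and we do not compute it. The van Dam–Haemers conjecture itself remains open.

### Method and credits

Wang and Stanley [16] treat the Smith normal form as a system of gcds of minors. They handle small primes by local probabilities and large primes by the Ekedahl–Poonen sieve [3, 14]. In particular, a random integer matrix with surplus rows has all invariant factors equal to $1$ with positive probability.

In Section 2 we apply this idea to minors of $xI-S$, where $S$ is a random symmetric sign matrix. Maximal ideals of $\mathbb Z[x]$ take the place of primes. We find that a *bounded* number of coordinate vectors generate $\mathbb Z^n$ under $S$. A graph built from such an $S$ is determined by the numbers of walks between boundedly many of its vertices.

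In Sections 3–7 we attach to these vertices a frame made of long paths with very different lengths. We show that the ordinary spectrum determines the frame and then the walk counts.

Several other ideas are borrowed.

- Integer lattices generated by walks were introduced to this subject by Wang and Xu [15]. Their $\mathbb Z[x]$-module structure is used in [11, 17].
- Section 2 uses the corank process of Costello, Tao and Vu [1], short lists of dangerous primes as in Nguyen and Wood [12], and the anticoncentration arguments of Halász [6] and Odlyzko [13].
- The frame is inspired by the half-inverse theorem of Hochstadt and Lieberman [8] and by Gutkin and Smilansky's work on quantum graphs with independent lengths [4]. Section 5 is a discrete form of the secular determinant of [9].

Apart from textbook facts, everything we need is proved below.

### Standard facts

We write $A_G$ for the adjacency matrix of $G$, $J$ for an all-ones matrix, and $\mathbf 1$ for an all-ones vector.

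**(F1)** A graph cospectral with a $\rho$-regular graph is $\rho$-regular, because its largest eigenvalue equals its average degree. The same holds for both Laplacians, whose spectra determine the sum of the degrees and the sum of their squares.

**(F2)** Let a $\rho$-regular graph have eigenvalues $\rho,\theta_2,\dots,\theta_N$. The multiplicity of $\rho$ is the number of components. The complement has degree $d=N-1-\rho$, adjacency eigenvalues $d$ and $-1-\theta_i$, and Laplacian eigenvalues $0$ and $d+1+\theta_i$.

**(F3)** A symmetric perturbation of rank $r$ changes each eigenvalue multiplicity by at most $r$. Multiplicities are $1$ for a path and at most $2$ for a cycle. Laplacian eigenvalues are at most the number of vertices.

## 2. A sieve for gcds of minors over ℤ[x]

**Theorem 2.1.** There are an even integer $q\ge4$ and an integer $n_*$ with the following property. Let $n\ge n_*$ and $m\le n/200$, and let $Z$ be a graph on $[n]$ of maximum degree at most $2$. Let $S$ be a random symmetric $n\times n$ matrix such that:

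- $S_{ij}=0$ if $i=j$ or $ij\in Z$, and $S_{ij}=\pm1$ otherwise;
- the signs with $i,j\le m$ are prescribed arbitrarily;
- the other signs above the diagonal are independent and uniform.

Let $S_j$ be the leading $j\times j$ submatrix and put $\chi_j=\det(xI-S_j)$. With probability at least $1/2$, every maximal ideal of $\mathbb Z[x]$ that contains $\chi_{n-q},\dots,\chi_n$ also contains $2$.

Throughout the proof $n$ is large. Auxiliary notation is local to this section.

Call $S_j$ *spreading* if, for every $U\subseteq[j]$ with $|U|\le\sqrt n$, the submatrix with rows $[j]\setminus U$ and columns $U$ has rank $|U|$ modulo every odd prime.

**Lemma 2.2.** With probability $1-o(1)$, all $S_j$ with $j\ge n/100$ are spreading.

*Proof.* Fix $j$, $U$ and an odd prime $p$. Discard the rows in $[m]$, the rows in $U$, and the rows adjacent to $U$ in $Z$. At least $n/200-3\sqrt n$ rows remain, and their entries in the columns $U$ are independent uniform signs.

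A subspace of dimension $u$ contains at most $2^u$ sign vectors, since some $u$ coordinates determine its elements. Exposing the columns in turn, we see that they are dependent modulo $p$ with probability at most $\sqrt n\,2^{-n/200+4\sqrt n}$.

Take a union bound over $j$, $U$ and the odd primes $p\le n^{\sqrt n}$. There are $\exp(O(\sqrt n\log n))$ choices. Larger primes need no further argument. A minor that is nonzero modulo $3$ is a nonzero integer of absolute value at most $|U|!\le n^{\sqrt n}$. ∎

Call an ideal $\mathfrak p\subset\mathbb Z[x]$ *relevant* if it has one of these forms:

- $(\varphi)$, with $\varphi$ monic and irreducible over $\mathbb Q$;
- $(p,\varphi)$, with $p$ an odd prime and $\varphi$ monic and irreducible modulo $p$.

Put $\|\mathfrak p\|=\min(|\mathbb Z[x]/\mathfrak p|,n)$. Let $\lambda$ be the image of $x$ in the fraction field of $\mathbb Z[x]/\mathfrak p$, and put $\kappa_j=\dim\ker(S_j-\lambda)$. Then $\kappa_j\ge1$ if and only if $\chi_j\in\mathfrak p$.

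*Step $j$* reveals the column $y=(S_{i,j+1})_{i\le j}$. Always $\kappa_{j+1}\le\kappa_j+1$. Moreover,
$$\kappa_{j+1}=\kappa_j-1\quad\text{if } y\not\perp\ker(S_j-\lambda).\tag{1}$$
To see this, let $(v,v_*)\in\ker(S_{j+1}-\lambda)$. Pair the equation $(S_j-\lambda)v+v_*y=0$ with a vector of $\ker(S_j-\lambda)$ not orthogonal to $y$. This gives $v_*=0$, so the new kernel is $\ker(S_j-\lambda)\cap y^\perp$.

Call step $j$ *exceptional for $\mathfrak p$* if $S_j$ is spreading, $\kappa_j\ge1$, and $y\perp\ker(S_j-\lambda)$.

**Lemma 2.3.** Let $j\ge n/100$. Conditionally on $S_j$, step $j$ is exceptional for $\mathfrak p$ with probability at most $\min(0.35,\|\mathfrak p\|^{-1/18})$.

*Proof.* We may assume that $S_j$ is spreading and $\kappa_j\ge1$.

First let $\mathfrak p=(p,\varphi)$ and $f=\deg\varphi$. If the step is exceptional, then $y$ is orthogonal to every Galois conjugate of the eigenspace. Hence $y$ is orthogonal to $V=\ker\varphi(S_j)\subseteq\mathbb F_p^j$, an invariant subspace of dimension at least $f$.

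For $|U|\le\sqrt n$, the projection of $V$ to the coordinates outside $U$ has rank at least $\frac12\dim V$. Indeed, by spreading, the map $v\mapsto(S_jv)|_{[j]\setminus U}$ injects the kernel of this projection into its image.

Put $h=\min(\lceil f/2\rceil,\lceil\log n\rceil)$ and $\beta=\lceil n^{1/3}\rceil$. Since $2+\beta h\le\sqrt n$, we can greedily choose disjoint $h$-sets $I_1,\dots,I_\beta$ that avoid the zero positions of $y$, such that $V$ projects onto each $\mathbb F_p^{I_l}$. Fourier inversion and Hölder's inequality give
$$\Pr(y\perp V)\le\mathbb E_{v\in V}\prod_{l=1}^{\beta}\prod_{i\in I_l}\Big|\cos\frac{2\pi v_i}{p}\Big|\le\Big(\frac1p\sum_{a\in\mathbb F_p}\Big|\cos\frac{2\pi a}{p}\Big|^\beta\Big)^h.$$
The inner sum equals $\sum_{|a|<p/2}\cos^\beta(\pi a/p)$. It is at most $1+p/\sqrt\beta$, because $\cos u\le e^{-u^2/2}$ for $|u|\le\pi/2$. Therefore
$$\Pr(y\perp V)\le(p^{-1}+n^{-1/6})^h.$$
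This is at most $0.35$. Since $2/u\le u^{-1/3}$ for $u\ge3$, it is also at most $\min(p,n^{1/6})^{-h/3}\le\|\mathfrak p\|^{-1/18}$.

If $\mathfrak p=(\varphi)$, let $V$ be the reduction of $\mathbb Z^j\cap\ker\varphi(S_j)$ modulo a prime $p>n$. It is nonzero and invariant, and the same argument applies with $h=1$. ∎

For $0<\theta\le0.35$, Chernoff's bound gives
$$\Pr(\mathrm{Bin}(s,\theta)\ge2s/5)\le\psi(\theta)^s,\qquad\psi(\theta)=(5\theta/2)^{2/5}\big(5(1-\theta)/3\big)^{3/5}<1.$$
The ratio $\log\psi(\theta)/\log\theta$ is continuous and positive, and it tends to $2/5$ as $\theta\to0$. So it is bounded below by a positive constant. By Lemma 2.3 and stochastic domination, there is an absolute $\delta>0$ such that, for $j\ge n/100$ and $e-j\le s$,
$$\Pr\big(\text{at least }2s/5\text{ of the steps }j,\dots,e-1\text{ are exceptional for }\mathfrak p\ \big|\ S_j\big)\le\|\mathfrak p\|^{-\delta s}.\tag{2}$$

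**Lemma 2.4.** Fix integers $a\ge0$ and $b\ge\max(8,27a)$, and assume the event of Lemma 2.2. Let $n/10\le e\le n$, and let a relevant ideal $\mathfrak p$ contain $\chi_{e-b},\dots,\chi_e$. Then there is $j\ge e/10$, with $s=e-j\ge b$, such that $\chi_j,\dots,\chi_e\in\mathfrak p$ and at least $2s/5$ of the steps $j+a,\dots,e-1$ are exceptional for $\mathfrak p$.

*Proof.* Take the least $j\ge e/10$ with $\chi_j,\dots,\chi_e\in\mathfrak p$. Either $\kappa_{j-1}=0$, so that $\kappa_j=1$, or $j=\lceil e/10\rceil$ and $\kappa_j\le j$. In both cases $\kappa_j\le s/8$.

Suppose $u$ of the steps $j,\dots,e-1$ are exceptional. By (1), $1\le\kappa_e\le s/8+u-(s-u)$. So $u\ge7s/16$, and $u-a\ge2s/5$. ∎

The next lemma is the elimination step of the sieve. As in [16], we reduce from several polynomials to two by taking an integer combination.

**Lemma 2.5.** Fix $a\ge1$. If $\chi_j,\dots,\chi_{j+a}$ have no common complex root, then at most $n^3$ maximal ideals of $\mathbb Z[x]$ contain them all.

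*Proof.* Put $g=\sum_{l=1}^a u^{l-1}\chi_{j+l}$. Each root of $\chi_j$ is a root of $g$ for fewer than $a$ values of $u$. So some integer $u\in[1,an]$ makes $g$ coprime to $\chi_j$ over $\mathbb Q$. All eigenvalues involved have absolute value at most $n$. Hence
$$|\mathbb Z[x]/(\chi_j,g)|=\prod_{\chi_j(\lambda)=0}|g(\lambda)|\le\big(a(an)^a(2n)^n\big)^n\le2^{n^3}.$$
The claim follows from the Chinese remainder theorem. ∎

*Proof of Theorem 2.1.* Put $a_0=\max(8,\lceil3/\delta\rceil)$.

First apply Lemma 2.4 with $a=0$ and $b=a_0$ to the ideals $(\varphi)$. Given $S_j$, at most $n$ of them contain $\chi_j$. By (2), the probability that $\chi_{e-a_0},\dots,\chi_e$ have a common complex root for some $e\ge n/10$ is at most
$$o(1)+n\sum_{s\ge a_0}n^{1-\delta s}=o(1).$$

Next apply Lemma 2.4 with $e=n$, $a=a_0$ and $b=q\ge27a_0$. For $j\ge n/10$, let $\mathcal L_j$ be the set of relevant maximal ideals containing $\chi_j,\dots,\chi_{j+a_0}$ if these have no common complex root. Otherwise let $\mathcal L_j$ be empty. This set is determined by $S_{j+a_0}$ and has at most $n^3$ members.

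At most $\nu$ maximal ideals of $\mathbb Z[x]$ have a residue field of size $\nu$. Conditioning on $S_{j+a_0}$ and using (2), we find that the conclusion of the theorem fails with probability at most
$$o(1)+\sum_{s\ge q}\Big(\sum_{\nu\ge3}\nu^{1-\delta s}+n^{3-\delta s}\Big).$$
This is less than $1/2$ if $q$ is a large even constant and $n$ is large. ∎

Fix this $q$ from now on. Call the last $q$ indices of $[n]$ *terminals*. A symmetric $\{0,\pm1\}$-matrix $S$ of order $n$ is *good* if it satisfies two conditions.

1. Its zeros are exactly the diagonal and the edges of a graph $Z$ on $[n]$. This graph is a disjoint union of $q/2$ paths whose endpoints are the terminals, and all but one of the paths are single edges.
2. The vectors $S^je_i$, with $j\ge0$ and $i$ a terminal, generate the group $\mathbb Z^n$.

Condition 2 says that the matrix with columns $S^je_i$, for $j<n$ and $i$ terminal, has all its invariant factors equal to $1$.

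**Corollary 2.6.** For large $n$ and $m\le n/200$, every symmetric $m\times m$ matrix with zero diagonal and off-diagonal entries $\pm1$ is the leading block of a good matrix of order $n$.

*Proof.* Choose $Z$ as in condition 1, ordering the long path so that no edge lies inside $[m]$. Take $S$ satisfying the conclusion of Theorem 2.1. Let $\mathcal M$ be the quotient of $\mathbb Z^n$ by the subgroup generated in condition 2. It is a $\mathbb Z[x]$-module, with $x$ acting as $S$.

For $j\ge n-q$, the natural map $\mathbb Z^j\to\mathcal M$ is onto. It intertwines $S_j$ with $S$, since $Sv-S_jv$ is supported on terminals. So $\chi_j$ annihilates $\mathcal M$. If $\mathcal M\ne0$, it has a simple quotient $\mathbb Z[x]/\mathfrak m$, and Theorem 2.1 gives $2\in\mathfrak m$. Thus it suffices to check generation modulo $2$.

Modulo $2$ we have $S\equiv J+I+A_Z$. For a single-edge path $ab$ we get $Se_a\equiv\mathbf 1+e_a+e_b$. So the generated subspace contains $\mathbf 1$. It is therefore invariant under $J$, and hence under $A_Z$. It contains the endpoint vectors of every path, so it is all of $\mathbb F_2^n$. ∎

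## 3. The construction

Put $k=2q$ and $E=3q$. The parameters are integers $L\ge3$, $n$ and $r$, with
$$t=L^E,\qquad n\ge100t^2,\qquad D=n-3,\qquad r\text{ even},\quad2\le r\le4t+6.$$

**The lift.** Given a good $S$ of order $n$, let $\Lambda$ be the graph on $[n]\times\{\pm1\}$ in which $(i,\epsilon)\sim(j,\epsilon')$ if and only if $S_{ij}=\epsilon\epsilon'$. The $k$ vertices over terminals are called *ports*. They have degree $D+1$, and all other vertices have degree $D$. The matrix $A_\Lambda$ is similar to $S\oplus(J-I-A_Z)$.

**The filler.** Since $D+1+r\ge(r+2)^2$, we can write $D+1+r=a(r+1)+b(r+2)$ with $a,b\ge0$ and $a+b\ge2$. Let $Q$ be the disjoint union of $a$ copies of $K_{r+1}$ and $b$ copies of $K_{r+2}$ minus a perfect matching. Put
$$R=(t-1)K_{D+1}\sqcup\overline Q.$$
The graph $Q$ is $r$-regular, with eigenvalues in $\{r,0,-1,-2\}$. The graph $R$ is $D$-regular and has $t$ components. Its eigenvalues lie in $\{D,1,0,-1,-1-r\}$, and $-1-r$ occurs.

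**Lemma 3.1.** $R$ is DS.

*Proof.* A graph cospectral with $R$ is $D$-regular, with $t$ components and $t(D+1)+r$ vertices. Some component has eigenvalue $-1-r$. By (F2), its complement has degree at least $r$, so it has at least $D+1+r$ vertices. All other components must then be $K_{D+1}$, and this one is cospectral with $\overline Q$. It remains to show that $Q$ is DS.

Let $Q_0$ be a component of a graph cospectral with $Q$. Its complement is regular, say of degree $g$. Apart from one copy of $g$, the eigenvalues of $\overline{Q_0}$ lie in $\{-1,0,1\}$. By interlacing, $\overline{Q_0}$ has no induced three-vertex path, so it is a union of cliques $K_{g+1}$. There are at least two cliques because $r>0$. Thus $g$ is a repeated eigenvalue, and $g\le1$.

So $Q_0$ is one of the two types used in $Q$. The numbers of vertices and components determine how many there are of each type. ∎

Put $P=\Lambda\sqcup R$, and define
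$$n_0=|V(P)|=2n+t(D+1)+r,\qquad n_1=n_0-D+2.$$

**The frame.** A *dumbbell* consists of two disjoint cycles, its *loops*, joined by a path, its *bar*. Let $F$ be a disjoint union of $q$ dumbbells. Give its $E$ loops and bars, in any order, the lengths
$$\ell_e=L^en\quad(1\le e<E),\qquad\ell_E=n_1+q-\sum_{e<E}\ell_e.$$
Lengths count edges, and $\ell_E\ge tn/2$. The graph $F$ has $n_1$ vertices. Exactly $k$ of them have degree $3$, and the rest have degree $2$.

**The graph $G$.** Join every vertex of $P$ to every vertex of $F$. Then delete a perfect matching between the $k$ ports and the $k$ vertices of degree $3$ in $F$.

The graph $G$ is connected and regular of degree $\rho=n_0+2=n_1+D$. Its order is
$$N=n_0+n_1=(2t+3)D+2t+2r+14.\tag{3}$$

**Theorem 3.2.** There is an absolute constant $L_0$ such that every graph $G$ constructed in this way with $L\ge L_0$ is DS.

We prove this in Sections 4–7. Suppose it is false. Then there is a sequence of such graphs $G$, with $L\to\infty$, each having a non-isomorphic cospectral mate $G'$. Asymptotic notation refers to this sequence, with $q$ fixed. The exception is $O(z^j)$, which denotes a formal power series divisible by $z^j$.

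Let $d=N-1-\rho=n_1-3$. We have
$$n_0,\ n_1,\ d=(\tfrac12+o(1))N,\qquad n=o(N),\qquad\ell_e=(1+o(1))L^en\quad(1\le e\le E).\tag{4}$$

## 4. The coarse structure of a mate

Deleting the vertices of degree $3$ from $F$ leaves $E$ paths. Up to a perturbation of rank $O(1)$, the matrix $A_G$ is the direct sum of $A_P$, the matrices of these paths, and a zero block of order $k$.

All but $O(n)$ eigenvalues of $P$ equal $-1$. Every eigenvalue of $S$ has multiplicity at most $q$, since by goodness no eigenvector vanishes on all terminals. Every eigenvalue of $J-I-A_Z$ has multiplicity at most $q/2+1$. Also, $2$ is not an eigenvalue of $R$. By (F3), the multiplicities in $G$ satisfy
$$\operatorname{mult}(-1)\ge n_0-O(n),\qquad\operatorname{mult}(0),\operatorname{mult}(1)=O(n),\qquad\operatorname{mult}(2)=O(1).\tag{5}$$
Moreover $\operatorname{mult}(D)\ge t-1$. This is shown by the vectors of sum zero that are supported on $R$ and constant on its components.

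For a partition $V_0\sqcup V_1$ of $V(G')$, a *gap* is a non-adjacent pair with one vertex in each part. Let $c_v$ be the number of gaps containing $v$.

**Lemma 4.1.** For large $L$, there is a partition of $V(G')$ with $|V_i|=n_i$ and with $k'\le k$ gaps. The induced graphs $P'=G'[V_0]$ and $F'=G'[V_1]$ have the following properties.

(a) Degrees are $D+c_v$ in $P'$ and $2+c_v$ in $F'$.

(b) Only $O(1)$ components of $F'$ are cycles.

(c) $\operatorname{rank}(A_{P'}+I)=O(n)$.

*Proof.* The complements $H$ and $H'$ of $G$ and $G'$ are $d$-regular and have the same Laplacian spectrum. In $H$, exactly $k$ edges join $V(P)$ to $V(F)$. So the second smallest Laplacian eigenvalue satisfies
$$\mu\le\frac{kN}{n_0n_1}=\frac{4k+o(1)}N.$$

*The partition.* Take a unit vector $f\perp\mathbf 1$ with $\sum_{uv\in E(H')}(f_u-f_v)^2=\mu$. Put $\eta=\sqrt{10\mu/d}=O(1/N)$. Each vertex $u$ has at least $0.9d$ neighbours $v$ in $H'$ with $|f_u-f_v|\le\eta$. Since $2.7d>N$, among any three vertices two have such a neighbour in common. Their values then differ by at most $2\eta$.

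The entries of $f$ have variance $1/N$, so $\max f-\min f\ge2/\sqrt N>4\eta$. Thus every entry is within $2\eta$ of exactly one of $\max f$ and $\min f$. This defines a partition, labelled so that $|V_0|\ge|V_1|$.

The gaps are the edges of $H'$ between the parts. Hence $k'(2/\sqrt N-4\eta)^2\le\mu$, which gives $k'\le k$. Each part has at least $0.9d$ vertices, so it contains a vertex in no gap. Therefore $D_i:=|V_i|-1-d\ge0$. Degrees in $G'[V_i]$ are $D_i+c_v$, and
$$D_0+D_1=N-2-2d=D+2.$$

*The sizes.* By (F2), $d+1+D=n_0$ is a Laplacian eigenvalue of $H'$ with multiplicity at least $t-1>k$. Deleting the $k'$ crossing edges is a perturbation of rank at most $k$. So $n_0$ is a Laplacian eigenvalue of $H'[V_0]$ or $H'[V_1]$. By (F3), $|V_0|\ge n_0$. Thus $D_0\ge D$ and $D_1\le2$.

Call a component of $F'$ *free* if it meets no gap. Free components are $D_1$-regular and completely joined to $V_0$. Consider the vectors of sum zero that are supported on free components and constant on each. They lie in the $D_1$-eigenspace of $G'$. So there are at most $\operatorname{mult}(D_1)+1$ free components.

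If $D_1\le1$, all but $O(1)$ vertices of $F'$ lie in free components of order at most $2$. This contradicts (5), since $n=o(N)$. Hence $D_1=2$ and $D_0=D$. This gives the sizes and (a). The cycle components are the free ones, so (5) gives (b).

*The rank.* Deleting the at most $k$ vertices with $c_v>0$ from $F'$ leaves $O(1)$ paths and cycles. By (F3), the multiplicities of $-1$ in $G'$ and $P'$ differ by $O(1)$. Now (5) gives (c). ∎

## 5. A formula for the characteristic polynomial

This section applies to both $G$ and $G'$, so we omit primes. Let $c$ be the number of gaps.

Let $B=\{v\in V_1:c_v>0\}$ be the set of *branch vertices*. The edges of $F$ split into cycle components, of lengths $m_j$, and *chains*, of lengths $\ell_e$. A chain is a path, possibly closed, with both ends in $B$ and no interior vertex in $B$. A closed chain is a *loop*. The number of chains is
$$\tfrac12\sum_{v\in B}(2+c_v)=|B|+\tfrac c2\le\tfrac{3k}2=E.\tag{6}$$
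Equality holds only if $c=k$ and $c_v=1$ for all $v\in B$.

### Removing the complete join

Let $\mathbf 1_i$ be the indicator vector of $V_i$, and put
$$M=A_G-\mathbf 1_0\mathbf 1_1^T-\mathbf 1_1\mathbf 1_0^T.$$
This matrix has diagonal blocks $A_P$ and $A_F$. Its only other nonzero entries are $-1$ at the gaps. Define $w_v=-c_v$ on $V_0$ and $w_v=c_v$ on $V_1$. Then
$$M\mathbf 1_1=2\mathbf 1_1+w,\qquad M\mathbf 1_0=D\mathbf 1_0-w.$$

Put $\alpha=x-2$, $\beta=x-D$, $\Omega=(xI-M)^{-1}$ and $g=c+w^T\Omega w$. We get $\Omega\mathbf 1_1=(\mathbf 1_1+\Omega w)/\alpha$ and $\Omega\mathbf 1_0=(\mathbf 1_0-\Omega w)/\beta$. So the quantities $\Omega_{ij}=\mathbf 1_i^T\Omega\mathbf 1_j$ are
$$\Omega_{11}=\frac{n_1}\alpha+\frac g{\alpha^2},\qquad\Omega_{00}=\frac{n_0}\beta+\frac g{\beta^2},\qquad\Omega_{01}=-\frac g{\alpha\beta}.$$
Since $\alpha-n_0=\beta-n_1=x-\rho$, the matrix determinant lemma gives
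$$\frac{\det(xI-A_G)}{\det(xI-M)}=(1-\Omega_{01})^2-\Omega_{00}\Omega_{11}=\frac{(x-\rho)\big(\alpha\beta(\alpha+n_1)+(\alpha+\beta)g\big)}{\alpha^2\beta^2}.$$
Put $\xi=\alpha\beta(\alpha+n_1)+c(\alpha+\beta)$ and $\tau=(\alpha+\beta)/\xi$. A second use of the same lemma gives
$$\det(xI-A_G)=\frac{(x-\rho)\xi}{\alpha^2\beta^2}\,\det(xI-M+\tau ww^T).\tag{7}$$

### Eliminating the chains

Substitute $x=z+z^{-1}$ and put $s=z^{-1}-z$. Then $\tau=2z^2+O(z^3)$.

Let $C$ be the $V_0\times B$ matrix with entry $1$ at each gap and $0$ elsewhere. Each chain has two ends. Let $\Pi$ be the incidence matrix with rows indexed by these ends and columns by $V_0\cup B$. Then $\Delta=\Pi^T\Pi$ is diagonal, with entries $2+c_v$ on $B$ and $0$ on $V_0$. The vector $w$ is supported on $V_0\cup B$. Define
$$M_0=\begin{pmatrix}A_P&-C\\-C^T&0\end{pmatrix},\qquad K=xI-M_0-z\Delta+\tau ww^T.$$
Since $zK=I+O(z)$, the matrix $K$ is invertible. Put
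$$T=s\,(K^{-1})_{B\times B}=I+O(z),\qquad\Theta=s\,\Pi K^{-1}\Pi^T-I.$$
If the ends $i,j$ lie at the vertices $u,v$, then $\Theta_{ij}=T_{uv}-\delta_{ij}$.

Introduce a variable $Y_e$ for each chain, and set
$$U=\bigoplus_eU_e,\qquad U_e=\begin{pmatrix}0&Y_e\\Y_e&0\end{pmatrix},\qquad\Phi(Y)=\det(I-\Theta U).$$
The polynomial $\Phi$ has constant term $1$ and degree at most $2$ in each variable. Its coefficients lie in $\mathbb Q(z)$ and are regular at $z=0$.

The *degree* of a rational function is the larger of the degrees of its numerator and denominator in lowest terms.

**Lemma 5.1.** We have
$$\det(xI-A_G)=(x+1)^{n_0}z^{-n_1}\,h(z)\prod_j(1-z^{m_j})^2\;\Phi\big((z^{\ell_e})_e\big),\tag{8}$$
where $h\in\mathbb Q(z)$ is nonzero. Both $h$ and the coefficients of $\Phi$ have degree $O(n)$.

*Proof.* A cycle component of length $m$ contributes the factor $z^{-m}(1-z^m)^2$ to (7).

Put $Y_e=z^{\ell_e}$. The interior of chain $e$ is a path with characteristic polynomial $z^{-(\ell_e-1)}(1-Y_e^2)/(1-z^2)$. By Cramer's rule, the four corner entries of its resolvent form the matrix
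$$zI+s\,\frac{U_e-Y_e^2I}{1-Y_e^2}=zI+sU_e(I+U_e)^{-1}.$$
For $\ell_e=1$ there is no interior. The expression then equals $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, which accounts for the edge itself.

Eliminating all chain interiors in (7) therefore leaves the Schur complement $K-s\Pi^TU(I+U)^{-1}\Pi$. Since $\prod_e(1-Y_e^2)=\det(I+U)$, Sylvester's determinant identity gives
$$\det\big(K-s\Pi^TU(I+U)^{-1}\Pi\big)\prod_e(1-Y_e^2)=\det K\cdot\det(I-\Theta U).$$
This proves (8), with $h$ equal to $(x+1)^{-n_0}\det K$ times a nonzero function of degree $O(1)$.

For the degree bounds, let $\mathcal W$ be the rational subspace spanned by the image of $A_P+I$ and the coordinate vectors of all vertices in gaps. It has dimension $O(n)$, by Lemma 4.1(c) for $G'$ and by construction for $G$.

The symmetric matrix $K-(x+1)I$ has its image in $\mathcal W\otimes\mathbb Q(z)$. Hence $K$ acts as the scalar $x+1$ on $\mathcal W^\perp$. On $\mathcal W$ it acts by a matrix of order $O(n)$, whose entries have degree $O(1)$ and a common denominator of degree $O(1)$. So $(x+1)^{-n_0}\det K$ and the entries of $T$ have degree $O(n)$. The matrix $\Theta$ has bounded order, so the same holds for the coefficients of $\Phi$. ∎

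**Lemma 5.2.**

(a) Let chain $e$ have its ends at $u$ and $v$, possibly equal. Setting all other variables to zero turns $\Phi$ into
$$(1-T_{uv}Y_e)^2-(T_{uu}-1)(T_{vv}-1)Y_e^2.$$

(b) Suppose $c_v=1$ for all $v\in B$, and let $p(v)\in V_0$ be the other vertex of the gap at $v$. Then $T_{vv}=1+2z^2+O(z^3)$. For $u\ne v$,
$$T_{uv}=\delta_{p(u),p(v)}\,z^2+\big((A_P)_{p(u),p(v)}-2\big)z^3+O(z^4).$$
The coefficient of $\prod_eY_e^2$ in $\Phi$ is nonzero at $z=0$.

(c) Suppose $F$ is a union of dumbbells. Then $\Phi|_{z=0}$ is the product, over dumbbells with loops $e,f$ and bar $b$, of
$$(1-Y_e)(1-Y_f)\big((1-Y_e)(1-Y_f)-4Y_eY_fY_b^2\big).$$

(d) In the situation of (c), write $Y_v$ for the variable of the loop at $v\in B$. Setting the bar variables to zero turns $\Phi$ into
$$\prod_{v\in B}(1-Y_v)\cdot\det\big(I-(2T-I)\operatorname{diag}(Y_v)\big).$$

*Proof.* Part (a) is a $2\times2$ determinant.

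For (b), write
$$zK=I-zM_0-z^2(\Delta-I)+2z^3ww^T+O(z^4).$$
The $B\times B$ blocks of $M_0$, $M_0^2$, $M_0^3$, $\Delta$ and $ww^T$ are $0$, $C^TC$, $C^TA_PC$, $3I$ and $J$. Expanding $(1-z^2)(zK)^{-1}$ gives
$$T=I+z^2(C^TC+I)+z^3(C^TA_PC-2J)+O(z^4).$$
The coefficient of $\prod_eY_e^2$ is $\pm\det\Theta$. At $z=0$, the matrix $\Theta$ is a direct sum of $3\times3$ blocks $J-I$, each of determinant $2$.

For (c) and (d), replace the two ends of each loop by their normalized sum and difference. On the difference, $\Theta$ acts as $-1$ and $U$ acts as $-Y_e$. This contributes the factor $1-Y_e$. The block of $\Theta$ on the sums is $2T-I$, and $U$ acts there as $\operatorname{diag}(Y_v)$. This proves (d).

At $z=0$, the block of $\Theta$ on a loop sum and the adjacent bar end is $\left(\begin{smallmatrix}1&\sqrt2\\\sqrt2&0\end{smallmatrix}\right)$. The remaining $4\times4$ determinant for a dumbbell is therefore $(1-Y_e)(1-Y_f)-4Y_eY_fY_b^2$. This proves (c). ∎

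## 6. The spectrum determines the frame and the walk counts

Primes again refer to $G'$. Let $E'\le E$ be the number of chains of $F'$, and let $m_j$ be the lengths of its cycle components. The frame $F$ has no cycle components. By (8), cospectrality gives
$$h\,\Phi\big((z^{\ell_e})_e\big)=h'\prod_j(1-z^{m_j})^2\,\Phi'\big((z^{\ell'_f})_f\big).\tag{9}$$

**Proposition 6.1.** Along a subsequence, and for large $L$, the chains of $F'$ can be labelled so that $\Phi'=\Phi$ and there is a label-preserving isomorphism $F\to F'$.

*Proof.*

**Step 1: separating the scales.** By (6) and Lemma 4.1(b), we may pass to a subsequence on which the numbers of chains and cycle components of $F'$ are constant. List all the lengths $\ell_e,\ell'_f,m_j$ as a vector $\mathbf v\in\mathbb Z^\nu$, where $\nu$ is constant. By a diagonal argument, we may assume that for each $\mathbf a\in\mathbb Z^\nu$ the sequence $|\mathbf a\cdot\mathbf v|/n$ is either bounded or tends to infinity.

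Let $\Gamma$ be the quotient of $\mathbb Z^\nu$ by the subgroup of those $\mathbf a$ for which it is bounded. This group is torsion-free. Let $\gamma_e,\gamma'_f,\omega_j\in\Gamma$ be the classes of the coordinate vectors belonging to $\ell_e,\ell'_f,m_j$. By (4), $\gamma_1,\dots,\gamma_E$ are linearly independent.

Expand (9) as $\sum_{\mathbf a}g_{\mathbf a}(z)z^{\mathbf a\cdot\mathbf v}=0$, with $\mathbf a\in\{0,1,2\}^\nu$. By Lemma 5.1, after clearing denominators the $g_{\mathbf a}$ are polynomials of degree $O(n)$. For large $L$, terms whose indices $\mathbf a$ lie in different classes of $\Gamma$ have no power of $z$ in common. So the sum over each class vanishes separately.

Fix one such large member of the sequence. In the group algebra $\mathbb Q(z)[\Gamma]$, with basis elements $[\gamma]$, we have shown that
$$h\,\Phi(y)=h'\prod_j(1-u_j)^2\,\Phi'(y'),\tag{10}$$
where
$$y_e=z^{\ell_e}[\gamma_e],\qquad y'_f=z^{\ell'_f}[\gamma'_f],\qquad u_j=z^{m_j}[\omega_j].$$

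**Step 2: every $\omega_j$ is zero.** Suppose $\omega_j\ne0$. Fix $e$ and write $\Phi=\Phi_0+\Phi_1Y_e+\Phi_2Y_e^2$, where the $\Phi_i$ do not involve $Y_e$. Consider the discriminant
$$\Psi=\Phi_1^2-4\Phi_0\Phi_2=(\partial\Phi/\partial Y_e)^2-4\Phi_2\Phi.$$
By Lemma 5.2(a,b), its constant term is $4(T_{uu}-1)(T_{vv}-1)\ne0$, where $u,v$ are the end vertices of $e$. So $\Psi(y)$ is nonzero, and its support lies in the span of the $\gamma_f$ with $f\ne e$.

Choose a homomorphism $\lambda:\Gamma\to\mathbb Q$ with $\lambda(\gamma_f)=\delta_{ef}$. The map $[\gamma]\mapsto\lambda(\gamma)[\gamma]$ is a $\mathbb Q(z)$-linear derivation. It sends $\Phi(y)$ to $y_e\,(\partial\Phi/\partial Y_e)(y)$, and $y_e$ is a unit. By (10), $(1-u_j)^2$ divides $\Phi(y)$. Therefore $1-u_j$ divides $(\partial\Phi/\partial Y_e)(y)$, and hence it divides $\Psi(y)$.

A nonzero multiple of $1-u_j$ has two support points that differ by a nonzero multiple of $\omega_j$. To see this, restrict to a coset of $\mathbb Z\omega_j$ on which it is nonzero. So $\omega_j$ lies in the rational span of $\{\gamma_f:f\ne e\}$. This holds for every $e$, and these spans intersect in $0$. This is a contradiction.

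Thus $\Phi(y)$ and $\Phi'(y')$ differ by a nonzero factor in $\mathbb Q(z)$. In particular, they have the same support.

**Step 3: matching the chains.** By Lemma 5.2(a,b), the support of $\Phi(y)$ contains every $\gamma_e$, and it contains $2\sum_e\gamma_e$. So the $\gamma'_f$ span a space of dimension at least $E$. Hence $E'=E$ and the $\gamma'_f$ are independent. By (6), $k'=k$ and every branch vertex of $F'$ has degree $3$. Both constant terms are $1$, so $\Phi(y)=\Phi'(y')$.

Comparing supports gives $\gamma_e=\sum_fa_{ef}\gamma'_f$ with nonnegative integers $a_{ef}$. It also gives $2\sum_ea_{ef}\le2$ for each $f$. The square matrix $(a_{ef})$ has no zero row and has column sums at most $1$. It is therefore a permutation matrix. Relabel so that $\gamma'_e=\gamma_e$.

Let $\phi_{\mathbf a}$ and $\phi'_{\mathbf a}$ be the coefficients of $Y^{\mathbf a}$ in $\Phi$ and $\Phi'$. We now have
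$$\phi_{\mathbf a}(z)\,z^{\mathbf a\cdot\ell}=\phi'_{\mathbf a}(z)\,z^{\mathbf a\cdot\ell'}\qquad(\mathbf a\in\{0,1,2\}^E).\tag{11}$$

**Step 4: the exact lengths.** All these coefficients are regular at $z=0$. So (11) gives $\mathbf a\cdot\ell\ge\mathbf a\cdot\ell'$ whenever $\phi_{\mathbf a}(0)\ne0$. For $\mathbf a=(2,\dots,2)$, both coefficients are nonzero at $0$ by Lemma 5.2(b). Hence $\sum_e\ell_e=\sum_e\ell'_e$.

For each dumbbell of $F$, with loops $e,f$ and bar $b$, Lemma 5.2(c) gives
$$\ell_e\ge\ell'_e,\qquad\ell_f\ge\ell'_f,\qquad\ell_e+\ell_f+2\ell_b\ge\ell'_e+\ell'_f+2\ell'_b.$$
The sum of all these inequalities is $2\sum\ell_e\ge2\sum\ell'_e$, which is an equality. So each one is an equality, and $\ell'=\ell$. By (11), $\Phi'=\Phi$.

The graph $F'$ has $n_1+q=\sum_e\ell'_e$ edges, so it has no cycle components.

**Step 5: the shape.** At $z=0$, the coefficient of $Y_e$ in $\Phi'$ is $-2$ if $e$ is a loop of $F'$, and $0$ otherwise. So the same $k$ labels are loops in $F$ and $F'$. Each of the $k$ branch vertices of $F'$ has degree $3$, so each carries exactly one loop. Thus $F'$ is a union of dumbbells.

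By Lemma 5.2(c), two loops $e,f$ and a bar $b$ form a dumbbell exactly when $Y_eY_fY_b^2$ occurs at $z=0$. So the dumbbells of $F$ and $F'$ agree. ∎

Identify $F'$ with $F$. For $v\in B$, let $p(v)$ and $p'(v)$ be the other vertices of the gaps at $v$ in $G$ and $G'$.

**Proposition 6.2.** The vertices $p'(v)$ are distinct. For all $u,v\in B$ and $j\ge0$,
$$(A_{P'}^j)_{p'(u),p'(v)}=(A_P^j)_{p(u),p(v)}.\tag{12}$$

*Proof.* By Lemma 5.2(d), the symmetric matrices $2T-I$ and $2T'-I$ have the same principal minors. Hence $T'_{vv}=T_{vv}$ and $T'_{uv}=\pm T_{uv}$.

Let $u\ne v$ and apply Lemma 5.2(b). The coefficient of $z^2$ in $T_{uv}$ is zero, so $p'(u)\ne p'(v)$. The coefficients of $z^3$ in $T_{uv}$ and $T'_{uv}$ are both negative, so the sign is $+$. Thus $T'=T$.

Let $W$ be the $k\times k$ matrix with $W_{uv}=\big((xI-A_P)^{-1}\big)_{p(u),p(v)}$, and define $W'$ in the same way. Eliminating the non-port vertices of $P$ from $K$ leaves
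$$\begin{pmatrix}W^{-1}+\tau J&I-\tau J\\I-\tau J&(x-3z)I+\tau J\end{pmatrix}.$$
Consequently
$$sT^{-1}=(x-3z)I+\tau J-(I-\tau J)(W^{-1}+\tau J)^{-1}(I-\tau J).$$
The matrices $T$, $W$, $W^{-1}+\tau J$ and $I-\tau J$ are invertible, as their leading terms at $z=0$ show. So this equation determines $W$ from $T$.

The same equation holds for $G'$, with the same $\tau$ because $k'=k$. Hence $W'=W$. Expanding in powers of $x^{-1}$ gives (12). ∎

## 7. The walk counts determine the rest

We now finish the proof of Theorem 3.2. This is where we need generation over $\mathbb Z$ and not only over $\mathbb Q$.

Give each $p'(v)$ the name $(i,\pm)$ of the corresponding port $p(v)$, and call it a port of $P'$. In $P'$, the ports have degree $D+1$ and all other vertices have degree $D$.

Define $\iota:\mathbb Z^n\to\mathbb Z^{V(P)}$ by $\iota e_i=e_{(i,+)}-e_{(i,-)}$. Then $\iota S=A_P\iota$ and $\langle\iota u,\iota v\rangle=2\langle u,v\rangle$.

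Since $S$ is good, each $u\in\mathbb Z^n$ can be written as $\sum_ig_i(S)e_i$, with $i$ running over the terminals and $g_i\in\mathbb Z[x]$. Set
$$\iota'u=\sum_ig_i(A_{P'})\big(e_{(i,+)}-e_{(i,-)}\big)\in\mathbb Z^{V(P')}.$$
By (12), inner products of such expressions are the same in $P'$ as in $P$. In particular, an expression for $u=0$ gives a vector of norm zero. So $\iota'$ is well defined, and
$$\iota'S=A_{P'}\iota',\qquad\langle\iota'u,\iota'v\rangle=2\langle u,v\rangle.$$

Let $\pi$ and $\pi'$ be the indicator vectors of the ports in $P$ and $P'$. By (12), $\langle\pi',\iota'u\rangle=\langle\pi,\iota u\rangle=0$. Since $A_{P'}\mathbf 1=D\mathbf 1+\pi'$, we get
$$\langle\mathbf 1,\iota'Su\rangle=D\langle\mathbf 1,\iota'u\rangle.$$
The functional $u\mapsto\langle\mathbf 1,\iota'u\rangle$ vanishes on the terminal vectors. By goodness it vanishes identically.

Thus each $\iota'e_j$, for $j\in[n]$, is an integer vector with squared norm $2$ and sum $0$. It equals $e_{j^+}-e_{j^-}$ for two vertices $j^+,j^-$ of $P'$. These $n$ vectors are orthogonal, so the $n$ pairs are disjoint. For a terminal $j$, the pair consists of the ports $(j,+)$ and $(j,-)$.

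Reading $A_{P'}\iota'e_j=\iota'Se_j$ at the vertex $i^\epsilon$ gives
$$(A_{P'})_{i^\epsilon,j^+}-(A_{P'})_{i^\epsilon,j^-}=\epsilon S_{ij}.$$
So $i^\epsilon\sim j^{\epsilon'}$ whenever $S_{ij}=\epsilon\epsilon'$. Hence $P'$ contains a copy of $\Lambda$ with the correct ports. This copy already uses the full degree of each of its vertices. Therefore $P'=\Lambda\sqcup R'$, where $R'$ is $D$-regular and has the same order as $R$.

We have shown that $G'$ is obtained from $G$ by replacing $R$ with $R'$. The vectors of sum zero supported on $R$ form an invariant subspace of $A_G$, on which $A_G$ acts as $A_R$. The action on the orthogonal complement depends on $R$ only through its order and degree. The same holds for $R'$ in $G'$. So $R$ and $R'$ are cospectral.

By Lemma 3.1, $R'\cong R$, and therefore $G'\cong G$. This contradiction proves Theorem 3.2. ∎

## 8. Proofs of the main results

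*Proof of Theorem 1.1.* Fix an integer $L\ge\max(L_0,3)$, so that $t=L^E$ is an absolute constant. Since $2t+3$ is odd, there is an even $r\in[2,4t+6]$ with
$$2r\equiv N-2t-14\pmod{2t+3}.$$
Define the integer $D$ by (3) and put $n=D+3$. Then $n=N/(2t+3)+O(1)$. If $C$ is large enough and $N\ge Cm$, then $n\ge\max(100t^2,200m)$ and Corollary 2.6 applies.

Choose a good $S$ whose leading $m\times m$ block has entry $+1$ on the edges of $X$ and $-1$ on its non-edges. The vertices $(i,+)$ with $i\le m$ induce a copy of $X$ in $G$. The graph $G$ is connected and regular, has $N$ vertices, and is DS by Theorem 3.2. ∎

*Proof of Corollary 1.2.* Put $m=\lfloor N/C\rfloor$. Each of the $2^{\binom m2}$ graphs on $[m]$ embeds as an induced subgraph in a regular DS graph on $N$ vertices. A given graph on $N$ vertices accounts for at most $N^m$ of them. So the number of isomorphism classes of regular DS graphs on $N$ vertices is at least
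$$2^{\binom m2}N^{-m}\ge e^{cN^2}$$
for an absolute $c>0$ and all large $N$.

By (F1), a Laplacian or signless Laplacian mate of a regular graph is regular of the same degree. It is therefore also an adjacency mate. So these graphs are determined by each of the three spectra. ∎
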